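\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\tr}{tr}

\title{Divisibility relations between two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

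\begin{abstract}
Two odd primes $p<q$ form a \emph{symmetric pair} if $q-p$ divides $p-1$.
Banks, Pollack, and Pomerance deduced from the Maynard--Tao theorem that there
are infinitely many such pairs. We prove the same for every nondegenerate
divisibility relation between two linear polynomials in $p$ and $q$, subject
only to local conditions. Behind this is a proof of Schinzel's hypothesis for
pairs of polynomials $d(a_im+b_i)+c_i$ in the two variables $d,m$. The results
are unconditional, and they include cases in which sieve methods are stopped by
the parity barrier. For example, symmetric pairs occur in all admissible pairs
of residue classes, and $q-2p$ divides $p+1$ infinitely often.
\end{abstract}

\maketitle

\section{Introduction}

Two odd primes $p<q$ form a \emph{symmetric pair} if $q-p$ divides $p-1$, that
is, if
\begin{equation}\label{sym}
p=dm+1,\qquad q=d(m+1)+1
\end{equation}
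for some positive integers $d$ and $m$. The notion is due to Fletcher,
Lindgren, and Pomerance \cite{FLP}. They showed that these are the pairs for
which the diagonal in Eisenstein's proof of quadratic reciprocity has equally
many lattice points on its two sides. For a symmetric pair, therefore,
\begin{equation}\label{leg}
\Big(\frac pq\Big)=\Big(\frac qp\Big)=(-1)^{(p-1)(q-1)/8}.
\end{equation}

Banks, Pollack, and Pomerance \cite{BPP} proved that there are infinitely many
symmetric pairs. Using sets of Heath-Brown \cite{HB}, they write down many
linear forms, any two of which give a symmetric pair when they are prime, and
they apply the Maynard--Tao theorem \cite{M}. This argument has no control over
which two forms are prime. It cannot produce the sign $-1$ in \eqref{leg}, since
that requires $p\not\equiv q\pmod 4$, and no three odd numbers are pairwise
related in this way. For a similar reason it says nothing about the relation
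$q-2p\mid p+1$. Such questions face the same parity barrier as the twin prime
problem; see \cite[\S8]{Po}. Our main theorem settles them.

\begin{theorem}\label{thm:main1}
Let
\[
F_i(d,m)=\frac{d(a_im+b_i)+c_i}{k}\qquad(i=1,2),
\]
where all coefficients are integers, $k,a_1,a_2>0$, $c_1c_2\ne0$, and
$a_1b_2\ne a_2b_1$. Let $Q\ge1$, and let $d_0,m_0$ be integers such that
$F_1(d_0,m_0)$ and $F_2(d_0,m_0)$ are integers coprime to $kc_1c_2Q$. Then
$F_1(d,m)$ and $F_2(d,m)$ are simultaneously prime for a Zariski dense set of
pairs of positive integers $(d,m)\equiv(d_0,m_0)\pmod Q$.

More precisely, there are arbitrarily large $x$ for which one value
$m=x^{o(1)}$ with $m\gg\log x$ occurs together with $x^{1-o(1)}$ values
$d\le x$.
\end{theorem}

If either variable is fixed in advance, the problem becomes a case of the prime
pair conjecture. The second variable gives very little extra room: only
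$O(x\log x)$ pairs $(d,m)$ make both values positive and at most $x$. Other
systems in two variables have been treated recently by Green and Sawhney
\cite{GS} and by Achenjang and Woo \cite{AW}; in those systems all polynomials
but one are linear.

Applied to \eqref{sym}, Theorem~\ref{thm:main1} is a Dirichlet theorem for
symmetric pairs. If $u<v$ are any integers coprime to $Q$ with $v-u\mid u-1$,
then infinitely many symmetric pairs have $p\equiv u$ and $q\equiv v\pmod Q$.
The case $u=3$, $v=5$, $Q=8$ shows that the sign $-1$ occurs infinitely often in
\eqref{leg}. The general divisibility relation is covered by the next theorem.

\begin{theorem}\label{thm:main2}
Let $A,B\in\Z[X,Y]$ have degree one. Suppose that the line $A=0$ has positive
slope and meets the line $B=0$ in a single point, which lies on neither axis.
Suppose also that for every $Q$ there are integers $u,v$ coprime to $Q$ with
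$A(u,v)\mid B(u,v)$. Then the pairs of primes $(p,q)$ with
$A(p,q)\mid B(p,q)$ are Zariski dense in the plane.
\end{theorem}

The last hypothesis is plainly necessary. So are the others, provided that $A$
involves both variables and $B/A$ is not constant. Indeed, if one of them fails,
the prime solutions lie on finitely many lines, and one is back at problems of
twin prime type.

Our proof belongs to the theory of divisibility graphs developed by Tao
\cite{Ta}, Helfgott and Radziwi\l\l\ \cite{HR}, and Pilatte \cite{Pi}. It owes
most to two recent preprints of OpenAI. From \cite{O1} (see also Walsh \cite{W})
we take the ideas of padding an integer with many auxiliary primes, and of
comparing a fixed shift with shifts in which some of these primes have been
freed. From \cite{O2} (see also Lichtman \cite[\S2]{Li}) we take the plan of
Section~\ref{sec:bil}: the graph on lattice vectors, the Diophantine and
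separation conditions at its vertices, and the circle method in the determinant.
We use no theorem from these preprints.

In effect, \cite[Theorem~3.1]{O2} treats the forms $av+1$ and $bv+1$ on average
over \emph{independent} $a$ and $b$, saving any fixed power of $\log x$. For
\eqref{sym} we need $a/b=m/(m+1)$. We get there in three steps. First we save a
power of the size of $a$ and $b$, which is far more than any power of $\log x$.
This saving lets us pass, by interpolation, to coefficients that are very close
together. Finally we pass from close coefficients to adjacent ones. In the first
and third steps, matrix concentration replaces the long counts of closed walks
in the earlier papers.

In Section~\ref{sec:thm} we deduce the theorems from Proposition~\ref{main}.
Sections~\ref{sec:rand} and~\ref{sec:bil} supply the tools for its proof, which
is given in Section~\ref{sec:main}. Section~\ref{sec:prob} lists some problems
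that remain open.

\section{The proofs of Theorems \ref{thm:main1} and \ref{thm:main2}}
\label{sec:thm}

Let $x$ be large, and put $L=\log x$, $\ell=\log L$, and $z=\exp(L^{1/10})$. An
integer is \emph{rough} if it has no prime factor up to $z$. A quantity is
\emph{negligible} if it is $O_A(L^{-A})$ for every $A$. Implied constants may
depend on all fixed data.

Say that a sequence $\alpha$ \emph{oscillates} if
\[
\Big|\sum_{n\equiv j\ (\mathrm{mod}\ q)}\alpha_nn^{-1-i\tau}\Big|
\le\exp(-L^{1/100})
\]
for all $j$, all $q\le\exp(L^{1/100})$, and all $|\tau|\le x^2$. A
\emph{bilinear function} is a function
\[
f(u)=\sum_{mn=u+c}\alpha_m\beta_n,
\]
where $c\ne0$ is a fixed integer and the following conditions hold.
\begin{itemize}
\item The sequences $\alpha,\beta$ take values in $[-1,1]$, and one of them
oscillates.
\item They are supported in $(M_1,2M_1]$ and $(N_1,2N_1]$ respectively, where
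$x^{1/6}\le M_1\le N_1$ and $M_1N_1\asymp x$.
\item The support of $\alpha$ consists of rough numbers, and that of $\beta$
consists of rough numbers multiplied by a fixed integer.
\end{itemize}
Let $\cH$ be the real Hilbert space of square-summable sequences, and put
\[
\ff(u)=L^{-3}(u/x)^{1/2}\big(f(uv)\big)_{v\ge1}\in\cH .
\]
For $u\le x^{1/10}$, which covers every use below, the divisor function has mean
square $O(L^3)$ on the progression $c\bmod u$ up to $O(x)$. Hence
$\|\ff(u)\|\le1$.

\begin{proposition}\label{main}
Fix an integer $h\ge1$ and a residue class $y_0\bmod Q'$. Suppose we are given
$L^{O(1)}$ pairs $(f,\bg)$, where $f$ is a bilinear function and $\bg$ is any
map from the positive integers to the unit ball of $\cH$. Then there are
positive integers $d_1,y\le\exp(L^{o(1)})$, with $\gcd(d_1,Q')=1$, $y>L$, and
$y\equiv y_0\pmod{Q'}$, such that for $u=d_1y$ and $u'=d_1(y+h)$ all the inner
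products
\[
\langle\ff(u),\bg(u')\rangle\quad\text{and}\quad\langle\ff(u'),\bg(u)\rangle
\]
are negligible.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We first choose $x$. By Page's theorem there is a constant $c>0$ such that, for
each $R$, the $L$-functions of the primitive characters of modulus at most $R$
have between them at most one real zero $\beta>1-2c/\log R$. If this zero
exceeds $1-c/\log R$, increase $R$ until $\beta=1-c/\log R$. Thus there are
arbitrarily large $R$ with no real zero beyond $1-c/\log R$. We take $x$ so that
$\exp(L^{1/100})$ is such an $R$.

Let $\varrho$ be the indicator of the rough numbers. For every character $\chi$
of modulus at most $R$, the Vinogradov--Korobov estimates now show that
\[
\sum_n\frac{\mu(n)\varrho(n)\chi(n)}{n^s}
=L(s,\chi)^{-1}\prod_{p\le z}\Big(1-\frac{\chi(p)}{p^s}\Big)^{-1}
\]
continues analytically to $\Re s\ge1-L^{-4/5}$, $|\Im s|\le x^3$, and is at most
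$L^{O(1)}$ in size there. By Perron's formula, the restriction of $\mu\varrho$
to any subinterval of $[x^{1/6},x]$ oscillates.

Multiply Vaughan's identity, with both cutoffs at $x^{1/5}$, by $\varrho$. For
$n\asymp x$ this gives $\varrho\Lambda=\Lambda^\sharp+\Lambda^\flat$, where
\[
\Lambda^\sharp(n)=\varrho(n)\sum_{e\mid n,\ e\le x^{2/5}}\lambda_e(n),\qquad
\Lambda^\flat=(\varrho\mu_{>x^{1/5}})*\big(\varrho\cdot(\Lambda_{>x^{1/5}}*1)\big),
\]
and $\lambda_e(n)\ll L$ is linear in $\log n$. Put
\[
\Theta(n)=\prod_{p\le z}\Big(1-\frac1p\Big)
\sum_{e\le x^{2/5}}\frac{\varrho(e)\lambda_e(n)}e .
\]
Consider any interval of numbers $n\asymp x$, and ignore negligible multiples
of $x$. By the fundamental lemma of the sieve, the sum of $\Lambda^\sharp$ over
the interval is the integral of $\Theta$. The sum of $\Lambda^\flat$ is zero, as
we see by summing first over the M\"obius variable. Since $\Theta$ is linear in
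$\log n$, the prime number theorem shows that $\Theta(n)-1$ is negligible for
$n\asymp x$.

Replace $Q$ by $k^2|c_1c_2|Q$. Then the $F_i(d,m)$ are integers coprime to $Q$
whenever $(d,m)\equiv(d_0,m_0)\pmod Q$. We may assume that
$h=a_1b_2-a_2b_1$ is positive. With $y=a_2(a_1m+b_1)$ we have
\[
F_1=\frac{dy+c_1'}{k_1},\qquad F_2=\frac{d(y+h)+c_2'}{k_2},
\]
where $(c_1',k_1)=(a_2c_1,a_2k)$ and $(c_2',k_2)=(a_1c_2,a_1k)$. The integers
$m\equiv m_0\pmod Q$ correspond to the integers $y$ in one class $y_0$ modulo
$Q'=a_1a_2Q$.

Let arithmetic functions vanish at nonintegers. For $x<n\le8x$, the function
$(2L)^{-1}\Lambda^\flat((n+c_i')/k_i)$ is a sum of $O(L)$ bilinear functions:
split both variables dyadically, and attach $k_i$ to the larger one. These are
our functions $f$. For $\bg$ we take all the maps
\[
\bg(u)=L^{-3}(u/x)^{1/2}\Big(\one_{v\in\cV}\,\one_{x<uv\le8x}\,
\Lambda^*\Big(\frac{uv+c_i'}{k_i}\Big)\Big)_{v\ge1}\qquad(u\le x^{1/10}),
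\]
extended by zero. Here $\Lambda^*$ is $\varrho\Lambda$ or $\Lambda^\sharp$, and
$\cV$ is the part of a class modulo $Q$ that lies in $(V,2V]$, for a power of
two $V\le x$.

Take $d_1,y,u,u'$ from Proposition~\ref{main}, and let $m$ correspond to $y$.
Choose $\cV$ so that $x\le uV<2x$ and $d_1v\equiv d_0\pmod Q$ for $v\in\cV$.
Write $F_i=F_i(d_1v,m)$. The proposition gives
\begin{equation}\label{replace}
\sum_{v\in\cV}\varrho\Lambda(F_1)\,\varrho\Lambda(F_2)
=\sum_{v\in\cV}\Lambda^\sharp(F_1)\Lambda^\sharp(F_2)+o(V).
\end{equation}

Parametrize the progression $\cV$, so that $F_1,F_2$ become integral linear
forms in one variable. Their leading coefficients and their resultant are less
than $z$ in size, and they are nonzero because $m$ is large. The number $\nu(p)$
of roots of $F_1F_2$ modulo $p$ is less than $p$. This is clear if $p\mid Q$,
and otherwise $v\equiv0\pmod p$ is not a root.

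For rough $e_1,e_2$, the conditions $e_i\mid F_i$ define one class modulo
$e_1e_2$ if $\gcd(e_1,e_2)=1$, and they are inconsistent otherwise. The sum of
$1/(e_1e_2)$ over the latter pairs is $O(L^2/z)$. Since $e_1e_2\le x^{4/5}$ and
$V=x^{1-o(1)}$, the fundamental lemma shows that the right side of
\eqref{replace} is
\[
\mathfrak S\sum_{v\in\cV}\Theta(F_1)\Theta(F_2)+o(V),\qquad
\mathfrak S=\prod_{p\le z}\Big(1-\frac{\nu(p)}p\Big)\Big(1-\frac1p\Big)^{-2}\gg1.
\]
This is $\gg V$. Proper prime powers contribute $O(x^{2/3})$. So the value $m$
occurs with $x^{1-o(1)}$ values $d=d_1v\le x$. Finally, a polynomial that
vanishes at all the pairs we have found must vanish on infinitely many lines
$m=\text{constant}$, and so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\alpha_1X+\alpha_2Y$ and $\beta_1X+\beta_2Y$ be the linear parts of $A$
and $B$. After changing the signs of $A$ and $B$, we may assume that
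$\alpha_1>0>\alpha_2$ and $k=\alpha_1\beta_2-\alpha_2\beta_1>0$. The equations
$A=d$, $B=dm$ have the solution
\[
X=\frac{d(-\alpha_2m+\beta_2)+c_1}k,\qquad Y=\frac{d(\alpha_1m-\beta_1)+c_2}k,
\]
where $c_1,c_2$ are integers and $(c_1/k,c_2/k)$ is the common point of the two
lines. The last hypothesis supplies $(d_0,m_0)$, so Theorem~\ref{thm:main1}
applies. The map $(d,m)\mapsto(X,Y)$ is birational, and so it preserves Zariski
density.
\end{proof}

\section{Random submatrices}\label{sec:rand}

The norm of a matrix is its operator norm. We use the following consequence of
the matrix Bernstein inequality \cite[Theorem~1.4]{Tr}. If the $X_j$ are
independent positive semidefinite matrices of order at most $n$, with
$\|X_j\|\le\beta$ and $\|\sum\E X_j\|\le\mu$, then for $u>0$,
\begin{equation}\label{bern}
\PP\Big(\lambda_{\max}\Big(\sum(X_j-\E X_j)\Big)\ge u\Big)
\le n\exp\Big(-\frac{u^2}{2\beta(\mu+u)}\Big).
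\end{equation}

Both lemmas of this section have the same setting. There is a finite set of
\emph{sites}, and a finite set of primes, divided into disjoint \emph{groups}.
For each of these primes $p$, the sites are partitioned into $\nu_p$
\emph{classes}, some of which may be empty. One class $R_p$ is chosen uniformly
at random, independently for each $p$.

First let $K$ be a matrix with at most $n$ rows and at most $n$ columns, each of
which has a site. Suppose that each group is attached either to the rows or to
the columns, and that every row or column carries one prime from each group
attached to it. Keep a row or column if its site lies in $R_p$ for every prime
$p$ that it carries, and call the resulting submatrix $A$. A
\emph{specialization} of $K$ is obtained by doing one of two things for each
group. We describe them for a group attached to the columns.
\begin{itemize}
\item \emph{Average}: multiply each column by $\nu_p^{-1/2}$, where $p$ is its
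prime from the group.
\item \emph{Freeze}: choose a prime $p$ of the group and one of its classes $R$,
and keep only the columns that carry $p$ and have their site in $R$.
\end{itemize}

\begin{lemma}\label{chaos}
Suppose that there are $j$ groups, and that every specialization has norm at
most $\theta$. If $\lambda\ge1$, then $\|A\|\le(5\lambda)^{j/2}\theta$ except
with probability at most $((n+1)^j-1)e^{-\lambda}$.
\end{lemma}

\begin{proof}
The case $j=1$ is the usual argument for sampling columns. We have
$AA^*=\sum_pC_pC_p^*$, where $C_p$ is the matrix frozen at $(p,R_p)$, and the
expected value of this sum is $\bar C\bar C^*$, where $\bar C$ is the averaged
matrix. Apply \eqref{bern} with $\beta=\mu=\theta^2$ and $u=4\lambda\theta^2$.

In general, there are at most $n+1$ ways to average or freeze the last group
that leave a nonempty matrix. Apply the induction hypothesis to each of them.
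Then condition on the first $j-1$ groups and use the case $j=1$.
\end{proof}

In the second lemma a row and a column may share primes. Let $K$ be a real
symmetric matrix indexed by at most $n$ pairs $(v,S)$, where $v$ is a site and
$S$ contains at most one prime from each of the groups $1,\dots,N$. Assume that
the entry at $(v,S),(v',S')$ vanishes unless $S\cup S'$ has at most one prime
from each group, and $v,v'$ lie in the same class for every $p\in S\cap S'$.

Define $K_i$ for $0\le i\le N$ as follows. Keep those $(v,S)$ such that, for all
$p$ in the groups after the $i$th, we have $p\in S$ if and only if $v\in R_p$.
Multiply each entry by $\nu_p^{-1/2}$ for every $p$ in the first $i$ groups that
lies in exactly one of $S,S'$. Thus $K_N$ is not random, and $K_0$ is a
submatrix of $K$. For $p$ in the $i$th group and a class $R$, let $C_{p,R}$ be
the part of $\nu_p^{1/2}K_i$ whose rows have no prime from the $i$th group and
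whose columns have $p\in S'$ and $v'\in R$.

\begin{lemma}\label{schur}
Suppose that $\|K_N\|\le\epsilon$, and that $\|C_{p,R}\|\le\tau$ in all cases.
Then $\|K_0\|\le2\epsilon$ except with probability at most
$2Nn\exp(-\epsilon^2/(10N^3\tau^2))$.
\end{lemma}

\begin{proof}
Put $\delta=\epsilon/N$. Condition on the groups after the $i$th, and suppose
that $\|K_i\|\le\lambda-\delta$, where $\lambda\le2\epsilon$. It is enough to
show that $\|K_{i-1}\|\le\lambda$ except with probability
$2n\exp(-\epsilon^2/(10N^3\tau^2))$.

Let $B_0$ be the part of $K_i$ on the pairs with no prime from the $i$th group.
On the other pairs, $K_i$ is block diagonal, with one block $B_{p,R}$ for each
prime of that group and each class. Put
\[
X_{p,R}=C_{p,R}(\lambda-B_{p,R})^{-1}C_{p,R}^*,
\]
so that $0\preceq X_{p,R}\preceq\tau^2/\delta$. Since
$\lambda-K_i\succeq\delta$, the same bound holds for its Schur complement:
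\[
\lambda-B_0-\sum_p\E X_{p,R_p}\succeq\delta .
\]
In particular $\|\sum\E X_{p,R_p}\|\le4\epsilon$. By \eqref{bern} with
$u=\delta$, we have $\lambda-B_0-\sum X_{p,R_p}\succeq0$ except with probability
$n\exp(-\delta^3/(10\epsilon\tau^2))$. The last matrix is the Schur complement
of $\lambda-K'$, where $K'$ is assembled from $B_0$, the $B_{p,R_p}$, and the
$C_{p,R_p}$. So $K'\preceq\lambda$. As $K_{i-1}$ is a principal submatrix of
$K'$, we get $K_{i-1}\preceq\lambda$. Now repeat the argument with $-K$.
\end{proof}

\section{A bilinear estimate}\label{sec:bil}

Let $\kappa>0$ be a sufficiently small absolute constant; constants implied in
$O(\kappa)$ are absolute. For the rest of the paper put
\[
G=\lfloor e^{\sqrt\ell}\rfloor,\qquad r=100G^{30},\qquad
Q_0=L^{1/10},\qquad Q_1=L^{1/\kappa}.
\]
Note that $r=L^{o(1)}$. We write $A\la B$ for $|A|\le L^{o(r)}B$.

Divide the primes in $(Q_0,2Q_0]$ as evenly as possible into $19r/20$
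\emph{small groups}, and the primes in $(Q_1,2Q_1]$ into $r/20$ \emph{large
groups}. Number all these groups from $1$ to $r$. Let $q_i$ be chosen uniformly
from the $i$th group, independently for each $i$, and put
$q_I=\prod_{i\in I}q_i$.

\begin{proposition}\label{typeII}
Put $\sigma=\kappa/10^5$. If $f$ is a bilinear function, $|I|\ge0.98r$, and
$\gamma$ takes values in $[-1,1]$, then
$\|\E\,\gamma(q_I)\ff(q_I)\|\le L^{-\sigma r}$.
\end{proposition}

\subsection{Reduction to a determinant equation}
Expand the square of the norm, using an independent copy $q_I'$. The probability
that $q_i=q_i'$ for more than $\kappa r/1000$ indices is
$\la L^{-\kappa r/10^4}$, which is acceptable. In the other terms write $q_I=wa$
and $q_I'=wb$, where $\gcd(a,b)=1$ and $w\la L^{r/1000}$. The equations
$mn-c=wav$ and $m'n'-c=wbv$ hold for some $v$ if and only if
$mn\equiv c\pmod w$ and
\[
t:=bmn-am'n'=c(b-a).
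\]
Fix $w$ and the classes of $m,n$ modulo $w$; there are $\la L^{3r/1000}$
choices. From now on $\alpha,\beta$ denote the sequences restricted to these
classes, and $\alpha',\beta'$ denote the original ones.

The numbers $a,b$ have one prime from each of $r_0$ small groups and $r_1$ large
groups, where $r_0\ge0.92r$ and $0.02r\le r_1\le0.05r$. Write $a=a_0a_1$ and
$b=b_0b_1$ accordingly, and put
\[
Y_0=Q_0^{r_0},\qquad Y_1=Q_1^{r_1},\qquad Y=Y_0Y_1 .
\]
Then $L^{0.09r}\le Y_0\le Y^{5\kappa}$. The size of $q_I$ and the number of its
values are both $wY$ up to factors $L^{o(r)}$. So it suffices to prove, for
coefficients $\gamma_b,\gamma_a'$ bounded by $1$, that
\begin{equation}\label{goal}
\Sigma:=\sum_{\gcd(a,b)=1}\gamma_b\gamma_a'
\sum_{t=c(b-a)}\alpha_m\beta_n\alpha'_{m'}\beta'_{n'}\la xYL^{-r/100}.
\end{equation}
Color the primes of the large groups \emph{left} or \emph{right} at random. A
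given term has all primes of $b_1$ left and all primes of $a_1$ right with
probability $4^{-r_1}$. We may therefore fix a coloring and impose this
condition.

Fix a smooth function $\psi$ that is $1$ on $[-1,1]$ and vanishes outside
$(-2,2)$. Put $T_1=3^{-r}x$, and insert in $\Sigma$ the factor
\begin{equation}\label{cut}
\psi\big(T_1\log(bmn/am'n')\big),
\end{equation}
which is $1$ in every term. Then detect the equation by
$\int_0^1e(\theta(t-cb+ca))\,d\theta$, where $e(\theta)=e^{2\pi i\theta}$. For
real $\theta$, let $\|\theta\|$ be the distance to the nearest integer. Put
$R=Y_0^{50}$, let $\mathfrak M$ be the set of $\theta$ such that
$\|q\theta\|\le R/Y$ for some $1\le q\le R$, and let $\mathfrak m$ be its
complement. Thus $\Sigma=\Sigma_{\mathfrak M}+\Sigma_{\mathfrak m}$, and
$|\mathfrak M|\le2R^2/Y$.

\subsection{The major arcs}
Here we follow the method of Matom\"aki and Radziwi\l\l\ \cite{MR}. Fix
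$a_0,b_0$ and $\theta=j/q+\xi$, where $q\le R$ and $|\xi|\le R/Y$. Fix also the
classes of the other six variables modulo $q$. Summing and integrating over
these choices costs a factor $Y^{-1+O(\kappa)}$. Absorb $e(-c\theta b)$ and
$e(c\theta a)$ into the coefficients.

Put $N=bmn$ and $N'=am'n'$. Regard
\[
\frac{NN'}{(xY)^2}\,e(\xi(N-N'))\,\psi(T_1\log(N/N'))
\]
as a function of $T_1\log(N/N')$ and $\log(N'/xY)$, and cut it off smoothly
outside the range $O(r)$ of the second variable. Its derivatives of order at
most four are bounded by $Y^{O(\kappa)}$. So its Fourier transform at
$(\tau_1,\tau_2)$ is bounded by
$Y^{O(\kappa)}(1+\tau_1^2)^{-1}(1+\tau_2^2)^{-1}$. Fourier inversion and
Cauchy's inequality now give
\[
|\Sigma_{\mathfrak M}|\le xY^{1+O(\kappa)}\sup(\mathcal I\mathcal I')^{1/2},
\qquad
\mathcal I=\int_{\mathbb R}\frac{|\Gamma(\tau)A(\tau)B(\tau)|^2}{1+\tau^2/x^2}\,d\tau .
\]
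Here $\Gamma,A,B$ are the Dirichlet polynomials in $b_1,m,n$ at $1+i\tau$, and
$\mathcal I'$ is the same integral for $a_1,m',n'$, with the argument of the
polynomials translated. We have $|\Gamma|\le1$. By the mean value theorem, the
integral of $|AB|^2$ over any interval of length $x$ is at most $L^{O(1)}$. The
same facts for the second triple give $\mathcal I'\la1$.

Let $\delta>0$ be a small absolute constant. The range $|\tau|>x^2$ and the set
where $|\Gamma|\le Y^{-\delta}$ contribute $\la Y^{-2\delta}$ to $\mathcal I$.
The rest is $\ll\sum_{\tau\in\cT}|AB|^2$ for a $1$-spaced set
$\cT\subset[-x^2,x^2]$ on which $|\Gamma|\ge Y^{-\delta}$. Let $j$ be least with
$Y_1^j\ge x^2$. The polynomial $\Gamma^j$ is supported on
$[x^2,x^{2+o(1)}]$, and its coefficients are bounded by
$j!^{r_1}\le L^{jr_1}=x^{2\kappa+o(1)}$. The discrete mean value theorem
therefore gives $|\cT|\le x^{5(\delta+\kappa)}$.

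By van der Corput's estimates there is an absolute $\delta_0>0$ such that
\[
\sum_{N<n\le2N}n^{i\tau}\ll N/|\tau|+N^{1-\delta_0}
\qquad(N\ge x^{1/6},\ 1\le|\tau|\le2x^2).
\]
If $\delta+\kappa<\delta_0/30$, the Hal\'asz--Montgomery inequality then shows
that $\sum_\cT|A|^2$ and $\sum_\cT|B|^2$ are $O(L)$. (For these tools see
\cite[Chapters~8 and~9]{IK}.) One of $A,B$ is bounded on $\cT$ by
$\exp(-L^{1/100})\le1/Y$, because one of the original sequences oscillates.
Hence $\mathcal I\la Y^{-2\delta}$, and
$|\Sigma_{\mathfrak M}|\le xY^{1-\delta+O(\kappa)}$. For small $\kappa$ this is
consistent with \eqref{goal}.

\subsection{The minor arcs as a matrix}
Put $J=\lfloor L^{1/20}\rfloor$ and $\Delta=(J+1)^{r_0}$, so that
$\Delta\ge L^{0.046r}$. Let $D$ run over the products of $J$ distinct primes from
each of the $r_0$ small groups, with $D$ coprime to $ab$. The number
$\mathcal N$ of such $D$ does not depend on $a,b$. To each $D$ and each term of
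$\Sigma_{\mathfrak m}$ attach the vectors
\[
\vv=(Dbm,n'),\qquad\vv'=(Dam',n),\qquad\text{so that}\quad\det(\vv,\vv')=Dt .
\]
We have $t\ne0$, since $b$ is coprime to $am'n'$, and $|t|\ll6^rY$ by
\eqref{cut}. A common prime factor of $m$ and $n'$ would exceed $z$ and divide
$t$, which is impossible. So $\vv$ is primitive, and likewise $\vv'$.

Restrict $D$ to one of $O(Jr)$ ranges $[D_0,2D_0)$, and put $X=D_0YM_1$. A
\emph{site} is a primitive vector $\vv$ with $X<v_1\le2^{r+2}X$. We define a
matrix $\sK$. A row is a triple $(\vv,S,b_1)$, where $\vv$ is a site, $S$ is a
divisor of $v_1$ made of $J+1$ distinct primes from each of the $r_0$ small
groups, and $b_1$ is a product of left primes as above. A column
$(\vv',S',a_1)$ is defined in the same way with right primes. The entry is zero
unless $D=\gcd(S,S')$ has $J$ primes from each group and lies in $[D_0,2D_0)$.
In that case it is
\[
\gamma_b\gamma_a'\int_{\mathfrak m}e(\theta(t-cb+ca))\,d\theta,\qquad
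b=\frac{Sb_1}D,\quad a=\frac{S'a_1}D,\quad t=\frac{\det(\vv,\vv')}D .
\]
Let $\sA$ be the submatrix on which $b_1\mid v_1$ and $a_1\mid v_1'$. Our part of
$\mathcal N\Sigma_{\mathfrak m}$ is the bilinear form of $\sA$, with the extra
factor
\begin{equation}\label{cut2}
\psi\big(T_1\log(v_1/v_2)-T_1\log(v_1'/v_2')\big),
\end{equation}
evaluated at the vectors $\alpha_{v_1/Sb_1}\beta'_{v_2}$ and
$\alpha'_{v_1'/S'a_1}\beta_{v_2'}$. For a small group with $j$ members we have
$\binom j{J+1}\le\frac{2j}{J+1}\binom{j-2}J$. So the squared norms of these two
vectors are
\begin{equation}\label{norms}
\la\mathcal NxY/\Delta .
\end{equation}

For a site $\vv$, choose $\vv^*\in\Z^2$ with $\det(\vv,\vv^*)=1$ and
$0\le v_1^*<v_1$, and put $\rho=v_1^*/v_1$. Every site $\vv'$ has the form
\begin{equation}\label{coord}
\vv'=y\vv+T\vv^*,\qquad T=\det(\vv,\vv'),\qquad|y+T\rho|\le2^{r+2}.
\end{equation}
Put $Z=Y^{1/1000}$. Call a row $(\vv,S,b_1)$ \emph{good} if
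\begin{equation}\label{good}
\|jD'\rho\|\ge\frac1{Zj}\qquad\text{whenever }1\le j\le Y^2,\ D'\mid S,\
S/D'\le Y_0^3,
\end{equation}
and define good columns in the same way.

For given $S$, condition \eqref{good} fails on a union of $x^{o(1)}$ intervals
of values of $\rho$, of total length $\la Y_0^3/Z$.Also $v_1^*v_2\equiv-1\pmod{v_1}$ and $x^{1/6}\le v_1\le N_1x^{o(1)}$. By Weil's
bound for Kloosterman sums and the Erd\H os--Tur\'an inequality, for fixed $v_1$
the number of $v_2\in(N_1,2N_1]$ that put $\rho$ in an interval of length $\xi$
is $\ll(\xi+x^{-1/20})N_1$. So \eqref{norms} improves by a factor $Y_0^3/Z$ when
the vectors are restricted to rows and columns that are not good.

The \emph{neighborhood} of $\vv$ consists of the sites $\vv'$ with
$|\det(\vv,\vv')|\le7^rD_0Y$. Any two of its sites have determinant at most
$20^rD_0Y$ in size. Let $\sK(\vv)$ and $\sA(\vv)$ be the restrictions of $\sK$
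and $\sA$ to this neighborhood, and let $\sK^\circ(\vv)$ and $\sA^\circ(\vv)$ be
their further restrictions to good rows and columns. These matrices have at most
$\exp(J^{1+o(1)})$ rows and columns.

We are now in the setting of Lemma~\ref{chaos}. The groups are the $2r_1$ left
and right parts of the large groups, and the classes for a prime $q$ are the
$q+1$ lines through the origin modulo $q$.

\begin{lemma}\label{special}
Every specialization of $\sK(\vv)$ has norm at most $Y^{O(\kappa)}$. Every
specialization of $\sK^\circ(\vv)$ has norm $\la\Delta^{1/2}$.
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be the products of the frozen left and right primes, and write
$b_1=gb_2$ and $a_1=g'a_2$. The norm of the specialization is
$\la(gg')^{1/2}Y_1^{-1}\|\mathsf C\|$, where $\mathsf C$ is the corresponding
submatrix without weights. By the \emph{row mass} we mean the largest absolute
row sum of $\mathsf C$, multiplied by $g'/Y_1$. The \emph{column mass} is the
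largest absolute column sum, multiplied by $g/Y_1$. By Schur's test, the norm of
the specialization is $\la$ the geometric mean of the two masses.

An entry is bounded by $\one_{t=c(b-a)}+2R^2/Y$. We call these two terms its
\emph{sparse} and \emph{dense} parts. Given a row, there are $\la Y_0^2$ choices
of $S'$ and $\la Y_1/g'$ choices of $a_2$. Also $t\la Y$, and each $t$ allows
$\la1$ sites, by \eqref{coord}. So both masses are $\la Y_0^2R^2$, which proves
the first assertion.

Now restrict to good rows and columns. Take a row $(\ww,S,b_1)$, with its value
of $\rho$, and let $D=S/b_0$. The vectors whose first entry is divisible by $D$
form the lattice $\cL_D$ of points $y\ww+tD\ww^*$. The sites of the neighborhood
that lie in $\cL_D$ belong to the parallelogram
\[
|t|\le20^rY,\qquad|y+tD\rho|\le20^r .
\]
By \eqref{good}, its first successive minimum is at least
$20^{-r}(YZ)^{-1/2}$. By Minkowski's second theorem, $\cL_D$ therefore has a
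basis in which these sites lie in a box
\begin{equation}\label{box}
|u_1|\le H_1,\quad|u_2|\le H_2,\qquad\text{where}\quad
Y\ll H_1H_2\la Y,\quad H_1,H_2\ge Y^{0.49}.
\end{equation}
In particular, a coset of a sublattice of index $i\le Y^{0.49}$ contains
$\la Y/i$ of them. The same holds if we start from a column. Put $E=Y^{1/100}$.

\smallskip
\emph{Case 1: $g'>E$.} We treat the dense and sparse parts separately. The sites
of the columns lie in a sublattice whose index is a divisor of $g'$ in
$(E,E^2]$. So the dense part has row mass $\la Y_0^2R^2/E$ and column mass
$\la Y_0^2R^2$, and its contribution is $\la1$.

For the sparse part, fix a row $(\ww,S,b_1)$ and a value of $a_2$. In
coordinates \eqref{coord} at $\ww$, a column with third entry $g'a_2$ that meets
this row has $T=cSb_1-cS'g'a_2$. Modulo $g'$ this is a fixed unit, so the frozen
lines determine $y$ modulo $g'$. Two such columns, with $S'\ne S''$, therefore
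force
\[
\|c(S'-S'')a_2\rho\|\la1/g' .
\]
Here $c(S'-S'')=jD'$, where $D'=\gcd(S,S',S'')$ is as in \eqref{good} and
$0\ne j\la Y_0^2$. Let $A\la Y_1/g'$ be an upper bound for $a_2$. By
\eqref{good}, the points $njD'\rho$ with $0\le n\le A$ are
$(Z|j|A)^{-1}$-separated modulo $1$. So the last display holds for
$\la ZY_0^2A/g'$ values of $a_2$. There are $\la Y_0^4$ pairs $S',S''$, and hence
the row mass is $\la1+Y_0^6Z/E\ll1$.

If $g>E$, the column mass is $\la1$ in the same way. If $g\le E$, fix a column
$(\ww',S',a_1)$. Choose $a_0$ in $\Delta$ ways and $b_0$ in $\la Y_0$ ways. The
site $\ww\in\cL_D$ of a row then determines $b_2$, and it satisfies
\[
w_1\equiv0\pmod{b_0},\qquad\det(\ww,\ww')/D\equiv-ca\pmod{b_0g}.
\]
These congruences are inconsistent if a prime of $b_0$ divides $w_1'$. Otherwise
they define a coset of index $b_0^2g$. So the column mass is
\[
\la\frac g{Y_1}\cdot\Delta Y_0\cdot\frac Y{Y_0^2g}=\Delta .
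\]
This settles Case 1. The case $g>E$ is symmetric.

\smallskip
\emph{Case 2: $g,g'\le E$.} Fix $a_0$ and $b_0$, at the cost of a factor
$\la Y_0^2$. The matrix becomes block diagonal in $D$, so we may fix $D$ as
well. In the coordinates \eqref{box} we have $t=\pm\det(u,u')$, and $u,u'$ lie
in sublattices $\cL,\cL'$ of $\Z^2$ with the coprime squarefree indices $g,g'$.
By Parseval's identity in the variables $b_2$ and $a_2$, the block has norm at
most $\sup_{\theta\in\mathfrak m}\|\mathsf E_\theta\|$. Here $\mathsf E_\theta$
is the matrix $(e(\theta\det(u,u')))$ on the points of $\cL$ and $\cL'$ in the
box. Put $\delta=Y_0^{-3}$. We claim that
\begin{equation}\label{twist}
\|\mathsf E_\theta\|\le\delta H_1H_2(gg')^{-1/2}\qquad(\theta\in\mathfrak m).
\end{equation}
This shows that the specialization has norm $\la Y_0^2\delta Y/Y_1=1$.

Suppose that \eqref{twist} fails. Take nonzero $w\in\cL$ and $w'\in\cL'$, and
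integers $l,l'\ge Y^{0.4}$ such that $lw$ and $l'w'$ lie in the box. Cover the
rows by $O(H_1H_2/gl)$ disjoint progressions of length $l$ and difference $w$,
and do likewise for the columns. On a pair of progressions the matrix is, up to
unimodular row and column factors, the $l\times l'$ matrix $(e(\theta'jj'))$,
where $\theta'=\theta\det(w,w')$. So this matrix has norm
$\gg\delta(ll')^{1/2}$. By Vinogradov's bilinear estimate its squared norm is
$\ll(ll'/q+l+l'+q)\log Y$, if $\theta'$ is within $q^{-2}$ of a reduced fraction
with denominator $q\le ll'$. Choosing $q\le\delta^3ll'$ by Dirichlet's theorem,
we conclude that
\begin{equation}\label{approx}
\|q\theta\det(w,w')\|\ll\delta^{-3}/(ll')\qquad\text{for some }q\le\delta^{-3}.
\end{equation}

Let $w,w'$ run over bases of $\cL,\cL'$ with entries at most $E$ in size, and
take $l=l'=\lfloor Y^{0.47}\rfloor$. The four determinants are at most $2E^2$ in
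size. They have no common prime factor, because modulo any prime one lattice is
the whole plane and the other is nonzero. So $1$ is an integer combination of
them with coefficients $O(E^2)$, and \eqref{approx} yields $q\le\delta^{-12}$
with $\|q\theta\|\ll\delta^{-12}Y^{-0.9}$.

Next take $w=(g,0)$ and $w'=(0,g')$, with $l=\lfloor H_1/g\rfloor$ and
$l'=\lfloor H_2/g'\rfloor$. We get $q'\le\delta^{-3}$ with
$\|q'gg'\theta\|\ll\delta^{-3}gg'/Y$. Since $gg'\|qq'\theta\|<1/2$, it follows
that
\[
\|qq'\theta\|=\|qq'gg'\theta\|/gg'\ll\delta^{-15}/Y .
\]
As $\delta^{-15}=Y_0^{45}$, this puts $\theta$ in $\mathfrak M$, a
contradiction.
\end{proof}

\subsection{Completion of the proof}
If the lines modulo the large primes were chosen at random, then
Lemmas~\ref{chaos} and~\ref{special}, with $\lambda=J^3$, would bound the norms
of $\sA(\vv)$ and $\sA^\circ(\vv)$ by numbers
\[
\Theta=Y^{O(\kappa)},\qquad\Theta^\circ\la(5J^3)^{r_1}\Delta^{1/2}\le\Delta^{3/4},
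\]
except with probability $\exp(-J^3/2)$. We take $\Theta,\Theta^\circ\ge1$, and
we now transfer these bounds to most actual sites $\vv$.

In the coordinates \eqref{coord}, the first entry of a site is $yv_1+Tv_1^*$.
Which pairs $(y,T)$ belong to the neighborhood, and whether \eqref{good} holds
at them, is decided by $\exp(J^{1+o(1)})$ linear inequalities in $(v_1,v_1^*)$.
These cut the triangle $0\le v_1^*<v_1\le2^{r+2}X$ into $x^{o(1)}$ convex cells.
Fix a cell, and fix $(v_1,v_1^*)$ modulo the product of all primes in the small
groups; this product is $x^{o(1)}$. Then $\sK(\vv)$ and $\sK^\circ(\vv)$ are
fixed, and $\sA(\vv)$ and $\sA^\circ(\vv)$ are selected from them by the lines
$yv_1+Tv_1^*\equiv0\pmod q$.

Put $k=\lfloor J^{3/2}\rfloor$. The trace of $(\sA(\vv)\sA(\vv)^*)^k$ is a sum of
$\exp(J^{5/2+o(1)})$ terms of size at most $1$. Each term involves the lines at
no more than $2kr$ primes, whose product is $x^{o(1)}$. By M\"obius inversion,
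the coprime pairs $(v_1,v_1^*)$ in a cell are equally distributed among the
primitive residue classes to any modulus $x^{o(1)}$, with error $Xx^{o(1)}$. So
the sum of the traces agrees with the random model up to $Xx^{o(1)}$. Summing
over all cells and classes, we obtain
\[
\sum_{(v_1,v_1^*)}\tr\big(\sA(\vv)\sA(\vv)^*\big)^k
\le X^2\exp(J^{1+o(1)})\,\Theta^{2k},
\]
and similarly for $\sA^\circ$.

Call $\vv$ \emph{exceptional} if $\|\sA(\vv)\|>2\Theta$ or
$\|\sA^\circ(\vv)\|>2\Theta^\circ$. Each pair $(v_1,v_1^*)$ comes from at most
$1+N_1/X$ sites with $N_1<v_2\le2N_1$. So at most $x\exp(J^{1+o(1)})4^{-k}$ of
these sites are exceptional. The rows at exceptional sites contribute $O(x)$ to
our bilinear form.

Sort the sites with $N_1<v_2\le2N_1$ into blocks according to
$\lfloor T_1\log(v_1/v_2)\rfloor$. The factor \eqref{cut2} joins a block only to
the five nearest blocks, and these lie in the neighborhood of each site of the
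block. Fourier inversion removes this factor at a bounded cost. For every block
that contains a nonexceptional site $\vv$, use $\sA^\circ(\vv)$ on the good rows
and columns and $\sA(\vv)$ elsewhere. By \eqref{norms} and Cauchy's inequality,
\[
\mathcal N\Sigma_{\mathfrak m}
\la\big(\Delta^{3/4}+Y^{O(\kappa)}Z^{-1/2}\big)\mathcal NxY/\Delta+x .
\]
Since $\Delta^{1/4}\ge L^{r/100}$, this proves \eqref{goal}, and with it
Proposition~\ref{typeII}.

\section{The proof of Proposition \ref{main}}\label{sec:main}

Put
\[
P=\lfloor\exp(G^2)\rfloor,\qquad M=\lfloor\exp(G^{30})\rfloor,\qquad
t=\lfloor\ell^{9/8}\rfloor .
\]
Let $\cP$ be the set of primes in $(P,P^2]$, and put
$\lambda=\sum_{p\in\cP}1/p=\log2+o(1)$. A \emph{random prime} takes the value
$p\in\cP$ with probability $1/(\lambda p)$. Put
$w_j(u)=\E[A\one_{A\mid u}]$, where $A$ is a product of $j$ independent random
primes.

Let $I$ be a uniformly random subset of $\{1,\dots,r\}$ of size $0.99r$, and let
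$T$ be a uniformly random subset of its complement of size $t$. For given $I$,
put $W(u)=\E[q_T\one_{q_T\mid u}]$, where we average over $T$ and $q_T$. For one
of the given pairs $(f,\bg)$, and for given $q_I$, define
\[
\sk(u,u')=W(u)W(u')\Big(\langle\ff(q_Iu),\bg(q_Iu')\rangle^2
+\langle\ff(q_Iu'),\bg(q_Iu)\rangle^2\Big).
\]
We square so that $\sk\ge0$. Each square is still an inner product, namely of
$\ff^{\otimes2}$ and $\bg^{\otimes2}$ in $\cH\otimes\cH$.

\subsection{Close coefficients}

\begin{lemma}\label{close}
Let $D\le M^{1/2}$ be a product of primes from $\cP$, and put $U=M/D$. Let
$P\le H\le U^{1/2}$ and $w=w_j$, where $j\le2G$. Then
\[
\E\,\frac1{UH}\sum_{\substack{U<u,u'\le4U\\|u-u'|\le H}}w(u)w(u')\,\sk(Du,Du')
\]
is negligible, where the expectation is over $I$ and $q_I$.
\end{lemma}

\begin{proof}
Put $\delta=2H/U$. For a set $B$ of $0.99r+t$ indices and for real $\xi$, put
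\[
\Phi_B=\frac1\delta\sum_{\substack{U(2Q_1)^{-t}<u\le4U\\
0\le\xi-\log(q_Bu)\le\delta}}\frac{w(u)}u\,\ff(q_BDu)^{\otimes2}.
\]
We regard $\Phi_B$ as a function of the independent variables $q_i$, $i\in B$,
with values in $L^2(d\xi;\cH\otimes\cH)$. Define $\Psi_B$ in the same way with
$\bg$. Let $E_C$ denote averaging over the $q_i$ with $i\in C$, and let $T'$ be
an independent copy of $T$, given $I$.

In the inner product $\langle E_T\Phi_{I\cup T},E_{T'}\Psi_{I\cup T'}\rangle$
every term is nonnegative. Combine $q_T$ and $q_{T'}$ with the two variables of
summation, and note that $w(q_Tu)=w(u)$ and $W(Du)=W(u)$. If $U<u,u'\le4U$ and
$|u-u'|\le H$, the two intervals for $\xi$ overlap in length at least
$\delta/2$. So the expression in the lemma is
\begin{equation}\label{inner}
\ll\E\,\big\|E_T\Phi_{I\cup T}\big\|\,\big\|\Psi_{I\cup T'}\big\| .
\end{equation}

We first bound $\|\Phi_B\|$ and $\|\Psi_B\|$. Their squares are at most
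\[
\frac1\delta\sum_{|\log(u/u')|\le\delta}\frac{w(u)w(u')}{uu'},
\]
with $u,u'$ in the range of the sum defining $\Phi_B$. Let $A,A'$ be independent
products of $j$ random primes. On a dyadic range $u\asymp U'$ we have
$\delta U'\gg P^{1/2}$, and counting the solutions of $A\mid u$, $A'\mid u'$
gives
\[
\sum w(u)w(u')\ll U'\big(\delta U'+\E\gcd(A,A')\big).
\]
For $e$ composed of primes of $\cP$ we have $\PP(e\mid A)\le(2j)^j/e$, and the
sum of $1/e$ over such $e$ is bounded. So
\[
\E\gcd(A,A')\le\sum_ee\,\PP(e\mid A)^2\ll(4G)^{4G}\le P^{1/2}.
\]
There are $O(t\ell)$ dyadic ranges, and thus $\|\Phi_B\|,\|\Psi_B\|\le L$.

Now use the orthogonal decomposition $\Phi_B=\sum_{C\subset B}\Phi^C$ of Efron
and Stein \cite{ES}, where
\[
\Phi^C=\prod_{i\in C}(1-E_i)\prod_{i\in B\setminus C}E_i\,\Phi_B .
\]
Given $B=I\cup T$, the set $T$ is uniform among the subsets of $B$ of size $t$.
Hence, with $\eta=\sigma\kappa/4$,
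\begin{equation}\label{es}
\E\|E_T\Phi_B\|^2=\sum_C\PP(T\cap C=\emptyset)\|\Phi^C\|^2
\le(1-\eta)^tL^2+\sum_{|C|\le\eta r}\|E_{B\setminus C}\Phi_B\|^2 .
\end{equation}
The first term on the right is negligible.

For the others, fix $q_C$ and $u$, and put $n=q_CDu$, so that
$n\le4M(2Q_1)^{\eta r}\la L^{\sigma r/4}$. Let $b,b'$ be independent copies of
$q_{B\setminus C}$. The entries of $\ff(bn)$ are some of the entries of
$n^{1/2}\ff(b)$, in positions that do not depend on $b$. Fix $b'$ and apply
Proposition~\ref{typeII} with $\gamma(b)=\langle\ff(bn),\ff(b'n)\rangle$. This
gives
\[
\E\langle\ff(bn),\ff(b'n)\rangle^2\le n^{1/2}L^{-\sigma r}.
\]
By positivity, the term $u$ of $E_{B\setminus C}\Phi_B$ therefore has norm at
most $(w(u)/u)(\delta^{-1}n^{1/2}L^{-\sigma r})^{1/2}$. Now $\delta^{-1}\le M\la1$
and $\sum w(u)/u\ll\log M$, and there are at most $2^r$ sets $C$. So the last
sum in \eqref{es} is $\la L^{-\sigma r/2}$, and \eqref{inner} is negligible.
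\end{proof}

\subsection{Adjacent coefficients}
Put
\[
s=G^{10},\qquad b=\lfloor\ell^{2/3}\rfloor,\qquad
\epsilon=\exp(-\ell^{7/6}/3),\qquad N=\lfloor e^G\rfloor .
\]
Divide $\cP$ into $N$ groups, each of probability at most $2/N$. Let $\Pi(S)$ be
the product of the members of a set $S\subset\cP$, and let $S(n)$ be the set of
primes of $\cP$ that divide $n$. If $|S|=s$, call a prime $p\in\cP\setminus S$
\emph{bad for $S$} if two different products of $s-G$ members of $S$ are
congruent modulo $p$. Such a prime divides the difference of two products of $G$
members, so at most $2Gs^{2G}$ primes are bad for $S$.

For each $Z\subset\{1,\dots,b\}$ we perform an experiment, with probability
$\PP_Z$ and expectation $\E_Z$. Draw independent random primes
$p_1,\dots,p_{s-G}$, and let $D$ be their product. The $p_i$ with $i\notin Z$
are \emph{shared}. Form a list $S$ of length $s$ by replacing each $p_i$ with
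$i\in Z$ by a new random prime, and appending $G$ more new random primes. Form
$S'$ in the same way, with independent new primes.

The outcome is \emph{regular} if the shared primes and all the new primes lie in
different groups, no new prime of $S'$ is bad for $S$, and no new prime of $S$
is bad for $S'$. We then regard $S,S'$ as sets. The probability that the first
list is an ordering of a given set $S$ is $\nu(S)=C_s/\Pi(S)$, where
$C_s=s!/\lambda^s$.

The sites are now the integers from $1$ to $H_0=P^{3s}$, and the classes for $p$
are the residue classes modulo $p$. On the pairs $(v,S)$ in which $S$ consists
of $s$ primes from different groups, define a symmetric matrix by
\[
K\big((v,S),(v',S')\big)=\frac{\Pi(S\cup S')}{C_s}\sum_Z(-1)^{|Z|}\,
\PP_Z\big(\text{regular},\ S,\ S',\ hD=|v-v'|\big).
\]
It has order $\exp(O(G^{12}))$, and it has the form required in
Lemma~\ref{schur}. Let $K[n_0]$ be its submatrix on the pairs with
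$S=S(n_0+v)$.

\begin{lemma}\label{expand}
We have $\|K[n_0]\|\le4\epsilon$ for all but $M\exp(-G^{13})$ integers
$n_0\in(M,2M]$.
\end{lemma}

\begin{proof}
We first check the two hypotheses of Lemma~\ref{schur}. The quadratic form of
$K_N$ at a unit vector $\nu(S)^{1/2}\phi(v,S)$ is
\begin{equation}\label{ann}
2\sum_Z(-1)^{|Z|}\,\E_Z\,\one_{\rm regular}\sum_v\phi(v,S)\phi(v+hD,S'),
\end{equation}
where $\phi$ is extended by zero to all integers and all lists. Given $S$, the
probability that a new prime of $S'$ is bad for $S$, or shares a group with a
member of $S$, is $O(s^2/N)$. The same holds with $S,S'$ exchanged. By Cauchy's
inequality, dropping the regularity condition changes \eqref{ann} by
$O(2^bsN^{-1/2})$.

View $\phi$ as a symmetric function of $s$ independent random primes, with
values in $\ell^2(\Z)$, and let $E_i$ average over the $i$th prime. For
$C\subset\{1,\dots,b\}$ put
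\[
\phi^C=\prod_{i\in C}(1-E_i)\prod_{i\le b,\ i\notin C}E_i\prod_{i>s-G}E_i\,\phi .
\]
Averaging over the new primes of $S$ turns $\phi$ into the sum of those $\phi^C$
with $C\cap Z=\emptyset$. The alternating sum over $Z$ therefore leaves exactly
the pairs $\phi^C,\phi^{C'}$ with $C\cup C'=\{1,\dots,b\}$.

Among the $G+|C|$ coordinates consisting of $C$ and the last $G$, choose $|C|$
at which to apply $1-E_i$, and apply $E_i$ at the others. The resulting
functions are orthogonal, and by symmetry they have equal norms. Since $\phi^C$
is a projection of one of them,
\[
\|\phi^C\|^2\le\binom{G+|C|}{|C|}^{-1}\le(b/G)^{|C|}.
\]
Translation by $hD$ is an isometry, so we obtain
\[
\|K_N\|\le2\cdot3^b(b/G)^{b/2}+O(2^bsN^{-1/2})\le\epsilon .
\]

Next let $p$ be in the $i$th group. Apply Schur's test to $C_{p,R}$, giving
$(v,S)$ the weight $\prod q^{-1/2}$, taken over the $q\in S$ in groups before
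the $i$th. The weighted sum along the row $(v,S)$ is
\[
\sum_{(v',S')}\big|K\big((v,S),(v',S')\big)\big|\prod q^{-1},
\]
where $q$ now runs over the members of $S'\setminus S$ in groups before the
$i$th. Put $\Gamma=2^{G+b}(G+b)!$. From the definition of $K$,
\[
\big|K\big((v,S),(v',S')\big)\big|\le\Gamma\sum_Z
\PP_Z\big(\text{the shared set is }S\cap S',\ hD=|v-v'|\ \big|\ S\big).
\]
Given $v'$ and the shared set, the members of $S'$ in the groups from the $i$th
on are determined. The sum of $\prod q^{-1}$ over the choices for the other
members is at most $e^\lambda\le3$. So the row sum is at most
\[
3\Gamma\sum_Z\sum_\pm\PP_Z(v\pm hD\in R\mid S).
\]

The row is zero unless $p\notin S$ and $p$ is not bad for $S$. In that case each
of the last probabilities is at most $\binom sG^{-1}$. For $Z=\emptyset$ this is
because the $\binom sG$ equally likely values of $D$ are distinct modulo $p$.
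For $Z\ne\emptyset$, the $p_i$ with $i\in Z$ are independent of $S$ and give the
stronger bound $O((b+\log P)/P)$. The same argument, without the condition
$v'\in R$, bounds the weighted column sums by $6\cdot2^b\Gamma$. Hence
\[
\|C_{p,R}\|\le6\cdot2^b\,\Gamma\binom sG^{-1/2}\le G^{-3G}.
\]
By Lemma~\ref{schur}, $\|K_0\|\le2\epsilon$ except with probability
$\exp(-G^G)$.

The matrix $K[n_0]$ is $K_0$ with $R_p=-n_0\bmod p$. Put $k=G^{13}$, and expand
$\tr K[n_0]^{2k}$ as a sum over closed walks. The coefficients have total size
$\exp(O(G^{25}))$, and each multiplies the indicator of an event
\[
S(n_0+v_j)=S_j\qquad(1\le j\le2k).
\]
If this event is possible, it prescribes $n_0$ modulo each prime in the union of
the $S_j$, and it excludes at most $2k$ classes modulo each other prime of
$\cP$. Use inclusion--exclusion on the excluded classes, truncated at the depths
$B-1$ and $B$, where $B=G^{26}$. In the random model the two truncations differ
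by at most $(2k)^B/B!\le e^{-B}$. Each involves $\exp(O(G^{28}))$ arithmetic
progressions, and the frequency of a progression in $(M,2M]$ is its density plus
$O(1/M)$. So the frequency of the event differs from its probability by
$O(e^{-B})$. It follows that
\[
\frac1M\sum_{M<n_0\le2M}\tr K[n_0]^{2k}\le\exp(O(G^{12}))(2\epsilon)^{2k},
\]
and Markov's inequality completes the proof.
\end{proof}

Fix $I$ and $q_I$. Evaluate the bilinear form of $K[n_0]$ at the vectors whose
entries are
\[
W(n)\ff(q_In)^{\otimes2}\quad\text{and}\quad W(n)\bg(q_In)^{\otimes2},
\qquad n=n_0+v .
\]
Multiply by $C_s/H_0$ and average over $n_0\in(M,2M]$. The result is
$\sum_Z(-1)^{|Z|}\mathcal E_Z$, where
\[
\mathcal E_Z=\E_Z\,\one_{\rm regular}\,\Pi(S\cup S')
\sum_{\substack{S(n)=S\\S(n+hD)=S'}}\omega_D(n)\,\sk(n,n+hD).
\]
Here $\omega_D(n)$ is $(MH_0)^{-1}$ times the number of representations
$n=n_0+v$ with $1\le v\le H_0-hD$. Thus $\omega_D$ is supported in $(M,3M]$, it
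is at most $1/M$, and it is at least $1/(2M)$ on $(3M/2,2M]$.

The exceptional $n_0$ of Lemma~\ref{expand} contribute at most
$\exp(O(G^{12})-G^{13})$ in size. The others contribute
\[
\ll\frac{\epsilon C_s}M\sum_{\substack{n\le3M\\|S(n)|=s}}W(n)^2
\ll\epsilon\sum_{|S|=s}\nu(S)\,\E\gcd(q_T,q'_{T'})
\le\epsilon\,\E\gcd(q_T,q'_{T'}),
\]
where $q'_{T'}$ is an independent copy of $q_T$. A given set of $j$ indices lies
in $T'$ with probability at most $(100t/r)^j$, and each index of $T\cap T'$
contributes a factor $O(r\ell)$ to the expected gcd. So the last expectation is
at most $(1+O(t\ell))^t=\exp(O(\ell^{9/8}\log\ell))$. We conclude that
\begin{equation}\label{alt}
\sum_Z(-1)^{|Z|}\mathcal E_Z\quad\text{is negligible.}
\end{equation}

Suppose that $Z\ne\emptyset$. Write $D=D_1j$, where $D_1$ is the product of the
shared primes, and put $n=D_1u$, $U=M/D_1$, and $w=w_{G+|Z|}$. The product of
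the new primes of $S$ divides $u$, and that of $S'$ divides $u+hj$. Hence
\[
0\le\mathcal E_Z\le\E_Z\,\frac1U\sum_{U<u\le3U}w(u)w(u+hj)\,
\sk\big(D_1u,D_1(u+hj)\big).
\]
The variable $j$ is independent of $D_1$ and lies in $(P,P^{2b}]$. It takes any
given value with probability at most $2^bb!/j$. Split its range into $O(bG^2)$
dyadic intervals and apply Lemma~\ref{close}. Since $4^bb!\,bG^2=L^{o(1)}$, the
average of $\sum_{Z\ne\emptyset}\mathcal E_Z$ over $I$ and $q_I$ is negligible.
By \eqref{alt}, so is the average of $\mathcal E_\emptyset$.

Finally take $Z=\emptyset$, write $n=Dy$, and keep only the terms with
$y\equiv y_0\pmod{Q'}$. Then $\mathcal E_\emptyset$ is at least a weighted sum of
the quantities
\begin{equation}\label{final}
\langle\ff(u),\bg(u')\rangle^2+\langle\ff(u'),\bg(u)\rangle^2,
\qquad u=q_IDy,\quad u'=q_ID(y+h),
\end{equation}
with nonnegative weights that do not depend on $(f,\bg)$.

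We claim that the total weight is $\gg1$. Expand $W(y)$ and $W(y+h)$ using
$q_T$ and $q'_{T'}$. With probability $1-o(1)$ the outcome is regular and these
two products are coprime. In that case the conditions
\[
y\equiv y_0\ (\mathrm{mod}\ Q'),\qquad\frac{q_T\Pi(S)}D\ \Big|\ y,\qquad
\frac{q'_{T'}\Pi(S')}D\ \Big|\ y+h
\]
put $n=Dy$ in one class modulo $Q'q_Tq'_{T'}\Pi(S\cup S')$. By the fundamental
lemma, for a positive proportion of the $n\in(3M/2,2M]$ in this class, no
further prime of $\cP$ divides $y(y+h)$. These $n$ have $S(n)=S$ and
$S(n+hD)=S'$, and the claim follows.

Now sum over the $L^{O(1)}$ given pairs $(f,\bg)$, and average over $I$ and
$q_I$. We find a choice of $q_I,D,y$ for which all the quantities \eqref{final}
are negligible. Put $d_1=q_ID$. Then $d_1$ has no prime factor up to $Q_0$, we
have $y\ge M/P^{2s}>L$, and both $d_1$ and $y$ are at most $\exp(L^{o(1)})$. This
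completes the proof of Proposition~\ref{main}.

\section{Further problems}\label{sec:prob}

It is conjectured in \cite{FLP} that the number of primes up to $x$ that belong
to a symmetric pair is $\pi(x)/(\log x)^{\eta+o(1)}$, where
$\eta=1-(1+\log\log2)/\log2$. The upper bound is proved in \cite{BPP}. We have
not proved the lower bound. For the primes found here, $p-1$ has far more prime
factors than it should for a typical symmetric prime.

It is also asked in \cite{BPP} whether the graph of symmetric pairs has an
infinite component. An infinite path would need, for every large $x$, an edge
with one end on each side of $x$. This is another question on which the
Maynard--Tao theorem is silent. Can the present method supply such edges, and
can they be joined up?

Does Theorem~\ref{thm:main2} extend to polynomials $B$ of higher degree? For
example, does $q-p$ divide $p^2+1$ for infinitely many pairs of primes? Is there
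an analogue of Theorem~\ref{thm:main1} for three polynomials?

\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a
quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bibitem{BPP} W. Banks, P. Pollack, and C. Pomerance, \emph{Symmetric primes
revisited}, Integers \textbf{19} (2019), \#A54.

\bibitem{ES} B. Efron and C. Stein, \emph{The jackknife estimate of variance},
Ann. Statist. \textbf{9} (1981), 586--596.

\bibitem{FLP} P. Fletcher, W. Lindgren, and C. Pomerance, \emph{Symmetric and
asymmetric primes}, J. Number Theory \textbf{58} (1996), 89--99.

\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$},
arXiv:2410.04189.

\bibitem{HB} D. R. Heath-Brown, \emph{The divisor function at consecutive
integers}, Mathematika \textbf{31} (1984), 141--149.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility
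and parity}, arXiv:2103.06853.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc., Providence, 2004.

\bibitem{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla
conjecture}, arXiv:2611.28392.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in
short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem{M} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. (2)
\textbf{181} (2015), 383--413.

\bibitem{O1} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and
totient fibers}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors},
preprint, September 2026, github.com/openai/math.

\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic
Chowla conjecture}, arXiv:2310.19357.

\bibitem{Po} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded
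intervals containing many primes}, Res. Math. Sci. \textbf{1} (2014), Art.~12.

\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random
matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{W} M. N. Walsh, \emph{Shifted convolutions of divisor functions},
arXiv:2610.40439.

\end{thebibliography}

\end{document}
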